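# The standard conjectures for hyper-Kähler varieties of OG6 type

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Lefschetz standard conjecture for every projective hyper-Kähler manifold deformation equivalent to O'Grady's sixfold. This was the last open case among the known deformation types. The proof constructs a stable hyperholomorphic sheaf of rank 12 on the square of such a manifold. We also show that rational Hodge isometries between these varieties are algebraic.

## 1. Introduction

Let $X$ be a smooth complex projective variety of dimension $d$, with ample class $\xi$. The *Lefschetz standard conjecture in degree $i\le d$* asserts that the inverse of $\xi^{d-i}\colon H^i(X,\mathbb Q)\to H^{2d-i}(X,\mathbb Q)$ is induced by an algebraic cycle on $X\times X$. Its validity in all degrees implies all the standard conjectures for $X$, and is preserved by products [Kl].

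The known deformation types of hyper-Kähler (irreducible holomorphic symplectic) manifolds are $K3^{[n]}$, generalized Kummer, OG10 and OG6. The best previous results are as follows.

* **$K3^{[n]}$ type.** Charles and Markman proved the conjecture [CM].
* **Generalized Kummer type.** Foster proved it in dimension $2n$ when $n+1$ is prime [Fo]. It follows in all dimensions from work of Donovan, Wang and Zhang [DWZ] and a criterion of Foster; see [Kum, Proposition 4.3].
* **OG10 type.** Hartlieb and Shah proved it [HS, Theorem 6.1].
* **OG6 type.** Floccari proved it for O'Grady's resolutions of moduli spaces of sheaves on abelian surfaces [Fl]. Floccari and Fu extended this to crepant resolutions of singular OG6 varieties [FF]. These have Picard rank at least 2 and form families of dimension at most 4. The general polarized variety of OG6 type has Picard rank 1 and depends on 5 moduli.

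We settle the remaining type.

**Theorem A.** *The Lefschetz standard conjecture holds in all degrees for every projective hyper-Kähler manifold of OG6 type.*

Combining this with the results above gives:

**Corollary B.** *The standard conjectures hold for every product of projective hyper-Kähler manifolds of known deformation types. In particular, numerical and homological equivalence coincide on such a product.*

We also obtain the OG6 analogue of theorems of Buskin for K3 surfaces [Bu] and of Markman for $K3^{[n]}$ type [M4].

**Corollary C.** *If $X_1,X_2$ are projective of OG6 type, every Hodge isometry $H^2(X_1,\mathbb Q)\to H^2(X_2,\mathbb Q)$ is induced by an algebraic cycle.*

### Notation

Cohomology has rational coefficients. For a class or sheaf $x$ on $M$, we write $x'$ and $x''$ for its two pullbacks to $M\times M$. A superscript $(i,j)$ denotes the Künneth component in $H^i\otimes H^j$. A tensor in $V_1\otimes V_2$ is *nondegenerate* if it defines an isomorphism $V_1^*\to V_2$.

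For a sheaf $G$ of rank $r>0$, put $\kappa(G)=\operatorname{ch}(G)e^{-c_1(G)/r}$, with components $\kappa_i(G)\in H^{2i}$. If $M$ is hyper-Kähler, $q_M$ is its Beauville–Bogomolov form, and $\gamma_M\in H^2(M)\otimes H^2(M)$ is the inverse tensor.

Our main construction is the following.

**Theorem D.** *There are a projective manifold $X$ of OG6 type and a reflexive sheaf $F$ of rank 12 on $X\times X$ with these properties.*

1. *$F$ is slope-stable for $\eta'+\eta''$, for all $\eta$ in a nonempty open subset of the Kähler cone of $X$.*
2. *$\kappa_2(F)=-\frac12\big(c_2(X)'+c_2(X)''\big)-2\gamma_X$.*
3. *Let $P\subset H^4(X)$ be spanned by $c_2(X)$ and the products of degree 2 classes. Then $\kappa_4(F)$ induces a surjection $H^8(X)\to H^4(X)/P$.*

The strategy of deforming such a sheaf along twistor lines is that of [Ch, CM]. To construct $F$, we use the rational double cover $Y\dashrightarrow X$ of $K3^{[3]}$ type found by Mongardi, Rapagnetta and Saccà [MRS], which we rederive in modular form. On $Y\times Y$ lives Markman's rank 4 sheaf $W$ [M2]. The new point is that $\Lambda^2W$ gives rise to a sheaf on $X\times X$ whose ramification terms are exactly those needed for property 2. The idea of testing stability on the exceptional divisor over the diagonal comes from [M3].

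## 2. Theorem D implies Theorem A

We use two published results.

**Theorem 2.1** (Verbitsky [KV, Theorem 3.19]; Markman [M2, Corollary 6.12 and Proposition 6.17]). *Let $X$ be hyper-Kähler, and let $F$ be a reflexive sheaf on $X\times X$ with property 1 of Theorem D. Suppose that $\kappa_2(F)$ is invariant under the diagonal monodromy action. Then every hyper-Kähler manifold $X_1$ deformation equivalent to $X$ is joined to $X$ by a chain of twistor families along which $F$ deforms to a twisted reflexive sheaf $F_1$ on $X_1\times X_1$. Parallel transport takes $\kappa(F)$ to $\kappa(F_1)$.*

The chain starts with a very general $\eta$, and consecutive twistor lines meet at manifolds with trivial Picard group. Verbitsky's theorem extends a stable sheaf along each line. At the meeting points, stability is independent of the Kähler class. If $X_1$ is projective, then $\kappa(F_1)$ is algebraic [M2, §2.2], [CM, §4].

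**Proposition 2.2** ([CM, Corollary 2.4]). *Let $M$ be smooth projective of dimension $d\ge i$, satisfying the Lefschetz standard conjecture in degrees $<i$. Suppose that a cycle of codimension $i$ on $M\times M$ maps $H^{2d-i}(M)$ onto the quotient of $H^i(M)$ by the span of algebraic classes and of products of classes of lower degree. Then the conjecture holds for $M$ in degree $i$.*

*Proof of Theorem A.* Let $X_1$ be projective of OG6 type. Its odd cohomology vanishes [MRS], and the conjecture is trivial in degrees 0 and 6.

By properties 1 and 2, Theorem 2.1 applies to $F$. Properties 2 and 3 are preserved by parallel transport, so they hold for the algebraic classes $\kappa_2(F_1)$ and $\kappa_4(F_1)$. Since $\gamma_{X_1}$ is nondegenerate, $\kappa_2(F_1)$ induces an isomorphism $H^{10}(X_1)\to H^2(X_1)$. Proposition 2.2 gives the conjecture in degree 2. Applying it to $\kappa_4(F_1)$ then gives degree 4. ∎

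Sections 3–6 prove Theorem D.

## 3. The double cover

### 3.1. O'Grady's sixfold

Let $A$ be an abelian surface of Picard rank 1, and let $w=(1,0,-1)$, so that $w^2=2$. The stable sheaves with Mukai vector $w$ are
$$I_t=\mathcal I_x\otimes\xi,\qquad t=(x,\xi)\in T:=A\times\widehat A.$$
They satisfy $(-1)^*I_t\cong I_{-t}$.

Let $K$ be the Albanese fibre over $0$ of the moduli space of Gieseker semistable sheaves with Mukai vector $2w$. We use the following facts [OG, LS, Ra, PR].

* $K$ is a normal projective sixfold with rational singularities. Its singular locus is the strictly semistable locus $\Sigma=\{I_t\oplus I_{-t}\}\cong T/\pm1$.
* The blow-up $X$ of $K$ along $\Sigma$ is hyper-Kähler of OG6 type.
* Let $2\delta$ be the class of the exceptional divisor. Then $H^2(X)=H^2(K)\oplus\mathbb Q\delta$ is an orthogonal decomposition, $q_X(\delta)=-2$, and $\int_Xx^6=60\,q_X(x)^3$.

Let $K^\circ\subset K$ be the complement of the 256 points $I_t\oplus I_t$ with $t\in T[2]$. Let $X^\circ\subset X$ be its preimage.

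### 3.2. Equivariant sheaves

Let $S$ be the Kummer K3 surface of $A$, and identify $D^b(S)$ with $D^b([A/\pm1])$ by the McKay correspondence [BKR]. Let $\operatorname{Res}$ be the forgetful functor to $D^b(A)$, let $\operatorname{Ind}$ be its two-sided adjoint, and let $\mathrm{sgn}$ be the sign character.

Choose a generic Bridgeland stability condition $\sigma_A$ near the large volume limit. Its semistable objects of classes $w$ and $2w$, in the appropriate phase, are the Gieseker semistable sheaves, and the two notions of stable factor agree [Br, §§14–15], [MYY].

By [MMS], $\sigma_A$ induces a stability condition $\sigma$ in the distinguished component $\operatorname{Stab}^\dagger(S)$. An object $G$ is $\sigma$-semistable exactly when $\operatorname{Res}G$ is $\sigma_A$-semistable, and the phases agree. In particular, $\sigma$ is invariant under $\otimes\,\mathrm{sgn}$.

Let $u$ be the Mukai vector of $\operatorname{Ind}I_t$. It is fixed by $\otimes\,\mathrm{sgn}$. By adjunction, $u^2=4$, and $u$ pairs to $-1$ with the equivariant skyscraper sheaf at $0\in A$.

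Choose a $u$-generic stability condition $\tau$ so close to $\sigma$ that, for objects of class $u$,
$$\sigma\text{-stable}\ \Rightarrow\ \tau\text{-stable}\ \Rightarrow\ \sigma\text{-semistable}.$$
By [BM], the moduli space $Y=M_\tau(u)$ is a projective hyper-Kähler manifold of $K3^{[3]}$ type. It has a universal family $U$, because $u$ pairs to $-1$ with an algebraic class.

**Lemma 3.1.** *The functor $\operatorname{Res}$ defines a morphism $r\colon Y\to K$. On $Y^\circ=r^{-1}(K^\circ)$, tensoring with $\mathrm{sgn}$ defines an involution $\iota$, and $Y^\circ/\iota\cong K^\circ$. The fixed locus is*
$$Z=\{\operatorname{Ind}I_t: t\notin T[2]\}\cong (T\setminus T[2])/\pm1.$$
*The complements of $Y^\circ$ in $Y$ and of $X^\circ$ in $X$ have codimension at least 3.*

*Proof.* The family $\operatorname{Res}U$ consists of semistable sheaves with Mukai vector $2w$. Since $Y$ is simply connected, its classifying map lands in one Albanese fibre.

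For $t\notin T[2]$, the only nonzero proper subobjects of $I_t\oplus I_{-t}$ of the same phase are the two summands, and $(-1)^*$ exchanges them. So $\operatorname{Ind}I_t$ is $\sigma$-stable and belongs to $Y$. The Albanese fibre in question is therefore $K$.

We determine the fibres of $r$ over $K^\circ$. A stable sheaf has either no equivariant structure or exactly two. In the second case they are nonisomorphic, $\sigma$-stable, and exchanged by $\otimes\,\mathrm{sgn}$.

If instead $r(G)=[I_t\oplus I_{-t}]$ with $t\notin T[2]$, then $\operatorname{Res}G$ contains $I_t$ or $I_{-t}$. Adjunction gives a nonzero map from $\operatorname{Ind}I_t\cong\operatorname{Ind}I_{-t}$ to $G$. It is an isomorphism, since its source is stable and has the same class as $G$. This object is fixed by $\otimes\,\mathrm{sgn}$.

Thus $\iota$ is well defined, and the nonempty fibres of the proper map $Y^\circ\to K^\circ$ are its orbits. This map is finite, hence surjective for dimension reasons. Since $K^\circ$ is normal, the bijection $Y^\circ/\iota\to K^\circ$ is an isomorphism. The fixed locus is smooth, so its description follows in the same way.

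Finally, a projective birational morphism from a holomorphic symplectic manifold is semismall [Ka, Lemma 2.11]. Applied to $X\to K$ and to the Stein factorization of $r$, this shows that all fibres have dimension at most 3. ∎

### 3.3. Cohomology

By the codimension bound, restriction to $X^\circ$ or $Y^\circ$ is an isomorphism on $H^i$ for $i\le4$. In particular, $\iota$ acts on $H^{\le4}(Y)$, compatibly with products. Being a birational automorphism, it preserves $q_Y$. Write
$$H^2(Y)=V\oplus B,\qquad \gamma_Y=\gamma_V+\gamma_B,$$
where $V$ and $B$ are the $+1$ and $-1$ eigenspaces.

Let $b\colon\widehat Y\to Y^\circ$ be the blow-up of $Z$, with exceptional divisor $R$. Along $\Sigma$, the variety $K^\circ$ is locally $\mathbb C^4\times(\mathbb C^2/\pm1)$. Hence $\widehat Y/\iota=X^\circ$. The quotient map $\rho\colon\widehat Y\to X^\circ$ is a flat double cover ramified along $R$.

Identify $H^*(X^\circ)$ with $H^*(\widehat Y)^\iota$, so that $\delta=[R]$. For $z\in H^*(Z)$, write $\delta z$ for the Gysin image in $\widehat Y$ of the pullback of $z$ to $R$. This agrees with the cup product when $z$ is restricted from $Y$. The blow-up formula gives
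$$H^2(X)=V\oplus\mathbb Q\delta,\qquad H^4(X)=H^4(Y)^\iota\oplus\delta H^2(Z).\tag{1}$$
Here $H^2(Z)=H^2(T)$, and $V=H^2(K)$.

The map $r$ has degree 2, and the Fujiki constant of $Y$ is 15. Thus $15q_Y^3=120q_X^3$ on $V$, so $q_Y=2q_X$ there. Consequently
$$\gamma_X=2\gamma_V-\tfrac12\delta'\delta''.\tag{2}$$

The cokernels of $\rho^*\Omega_X\to\Omega_{\widehat Y}$ and $b^*\Omega_Y\to\Omega_{\widehat Y}$ are $\mathcal O_R(-R)$ and $\Omega_{R/Z}$, respectively. Since $K_{\widehat Y}=R$ and $c_1(Z)=0$, adjunction gives $c_1(\Omega_{R/Z})=2\delta|_R$. Therefore
$$\operatorname{ch}(\Omega_X)-\operatorname{ch}(\Omega_Y)=(e^{2\delta}-e^{-\delta})(1-e^{-\delta}),$$
and so
$$c_2(X)=c_2(Y)-3\delta^2.\tag{3}$$

## 4. Markman's bundle on $Y\times Y$

Let $\mathcal C$ be the relative $R\mathrm{Hom}$ complex of the two universal families on $Y\times Y$. Its fibre at $(G_1,G_2)$ computes $\operatorname{Ext}^*(G_1,G_2)$. Off the diagonal $\Delta$, only $\operatorname{Ext}^1$ is nonzero. These groups form a vector bundle $W$ of rank 4 on $(Y\times Y)\setminus\Delta$.

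Let $\beta$ be the blow-up of $Y\times Y$ along $\Delta$. On its exceptional divisor $D=\mathbb P(T_Y)$, let $\ell$ be the tautological line subbundle of the pullback of $T_Y$, and let $\ell^\perp$ be its symplectic orthogonal. The next lemma is proved in [M2, §4] for moduli of sheaves. We recall the argument, which applies unchanged.

**Lemma 4.1.** *$W$ extends to a vector bundle $\widetilde W$ on the blow-up, with $\widetilde W|_D\cong\ell^\perp/\ell$.*

*Proof.* Represent $\mathcal C$ by a complex of vector bundles $C^0\to C^1\to C^2$. Its restriction to $\Delta$ has cohomology sheaves $\mathcal O,T_Y,\mathcal O$. Near a point $(G,G)$, after removing an acyclic summand, it is therefore a complex $\mathcal O\to\mathcal O^6\to\mathcal O$ whose maps vanish on $\Delta$.

The derivatives of these maps in a normal direction $e\in\operatorname{Ext}^1(G,G)$ are the Yoneda products with $e$. Up to sign, they are the map $1\mapsto e$ and the symplectic pairing with $e$.

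Pull back by $\beta$ and divide both maps by a local equation of $D$. The first becomes a subbundle inclusion and the second becomes surjective. So we may take $\widetilde W$ to be the kernel of $\beta^*C^1\to\beta^*C^2$ modulo the saturated image of $\beta^*C^0$. ∎

Let $\Lambda=H^*(S)$, with the Mukai pairing. There is a unique $\lambda\in H^2(Y)$ such that
$$e^\lambda\operatorname{ch}(U)\sqrt{\operatorname{td}_S}=u_0+u_1+u_2+\cdots,\qquad u_i\in H^{2i}(Y)\otimes\Lambda,$$
satisfies $(u_1,u)=0$. Here $u_0=u$. The map $x\mapsto(u_1,x)$ is an isometry $u^\perp\cong H^2(Y)$ [BM, Theorem 6.10]. Using it, define
$$\psi\colon H^2(Y)\cong u^\perp\to H^4(Y),\quad x\mapsto(u_2,x),\qquad\text{and}\qquad a=(u_2,u).$$

By Grothendieck–Riemann–Roch, the K-theory class $-[\mathcal C]$ has first Chern class $\lambda'-\lambda''$ and $\kappa$-class $\sum_{i,j}(-1)^i(u_i',u_j'')$. Removing $\Delta$ does not change cohomology in degrees at most 10. Hence $c_1(W)=\lambda'-\lambda''$, and
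$$\begin{aligned}\kappa_2(W)&=a'+a''-\gamma_Y,\\ \kappa_3(W)^{(4,2)}&=(\psi\otimes1)\gamma_Y,\\ \kappa_4(W)^{(4,4)}&=\tfrac14a'a''+(\psi\otimes\psi)\gamma_Y.\end{aligned}\tag{4}$$

Restricting $-[\mathcal C]$ to $\Delta$ gives $-c_2(Y)=2a-\gamma_Y|_\Delta$. On a manifold of $K3^{[3]}$ type, $\gamma_Y|_\Delta=\frac34c_2(Y)$ [M2, §1.1]. Thus
$$a=-\tfrac18c_2(Y),\tag{5}$$
and $a$ is a sum of products of degree 2 classes.

Since $U$ is universal, there is a line bundle $N$ on $Y^\circ$ with
$$(\iota\times1)^*U\cong U\otimes\mathrm{sgn}\otimes N.\tag{6}$$
Applying (6) twice gives $\iota^*N\cong N^{-1}$.

**Lemma 4.2.** *The map $\psi$ is injective and commutes with $\iota^*$. Moreover,*
$$H^4(X)=\operatorname{Sym}^2V\oplus\operatorname{Sym}^2B\oplus\psi(V)\oplus\delta H^2(Z).\tag{7}$$

*Proof.* The Künneth factors of $\operatorname{ch}(U)$ generate the ring $H^*(Y)$. This follows from Markman's formula for the diagonal [M1], extended to moduli of stable complexes in [MZ]. So $H^4(Y)$ is spanned by the images of $\operatorname{Sym}^2H^2(Y)$ and $\psi$. Since $b_2(Y)=23$ and $b_4(Y)=299=276+23$, both maps are injective and their images are complementary.

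Let $\epsilon$ be the isometry of $\Lambda$ induced by $\otimes\,\mathrm{sgn}$. It fixes $u$. By (6) and uniqueness of the normalization, $(\iota^*\otimes1)u_i=(1\otimes\epsilon)u_i$ for $i=1,2$. Hence $\psi$ commutes with $\iota^*$. Now take invariants and use (1). ∎

## 5. Stability of $\Lambda^2W$

We first choose an ample integral class $h$ on $K$ and an ample rational class $\omega$ on $Y$ such that
$$h=\omega+\iota^*\omega\quad\text{in }H^2(Y).\tag{8}$$
Start with any ample $\omega_0$ on $Y$. The $(1,1)$-class $h_0=\omega_0+\iota^*\omega_0$ lies in $V=H^2(K)$. It is the class of a $\mathbb Q$-Cartier divisor, because $K$ has rational singularities. Choose $h$ so that $h-h_0$ is also ample on $K$, and set $\omega=\omega_0+\frac12(h-h_0)$.

Let $G$ be a torsion-free sheaf on an open subset of $Y\times Y$ whose complement has codimension at least 2. Write $c_1(G)=x'+y''$, and define
$$\deg G=q_Y(x+y,h).$$
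This degree is invariant under $\iota\times1$ and $1\times\iota$, and $\deg W=0$. By (8) and the Fujiki relation, every nonzero effective divisor has positive degree.

**Lemma 5.1.** *Let $\mathcal T$ be the bundle associated with $T_Y$ by a finite-dimensional representation of $\mathrm{Sp}_6$. If a line bundle $L$ has a nonzero map to $\mathcal T$, then $q_Y(c_1(L),h)\le0$. If equality holds, then $L$ is trivial, and the resulting section is $\mathrm{Sp}(T_yY)$-invariant at each $y\in Y$.*

*Proof.* Put $x=c_1(L)$. The line bundle $L$ maps nontrivially to some $T_Y^{\otimes m}$. So does $\iota^*L$, since $\iota$ is an isomorphism outside codimension 2.

By Yau's theorem, $T_Y^{\otimes m}$ is semistable of slope zero for every Kähler class. Thus $q_Y(x,\cdot)$ and $q_Y(\iota^*x,\cdot)$ are nonpositive on the Kähler cone. Now (8) gives the inequality.

If equality holds, $q_Y(x,\cdot)$ vanishes at the interior point $\omega$ of that cone. Hence $x=0$, and $L$ is trivial. By Bochner's principle, the section is parallel. It is therefore invariant under the holonomy group, which is Zariski dense in $\mathrm{Sp}(T_yY)$. ∎

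**Proposition 5.2.** *Every subsheaf $G\subset\Lambda^2W$ of rank $0<k<6$ has negative degree.*

*Proof.* We may assume that $G$ is saturated. Extend it to a saturated subsheaf $\widetilde G\subset\Lambda^2\widetilde W$. This is a subbundle at the generic point of $D$. Write
$$\det\widetilde G=\beta^*(L_1\boxtimes L_2)(mD).$$
Restrict the map $\det\widetilde G\to\Lambda^k\Lambda^2\widetilde W$ to $D$, and push forward along $\pi\colon D\to Y$. We obtain a nonzero map
$$L_1\otimes L_2\longrightarrow\pi_*\big(\ell^{-m}\otimes\Lambda^k\Lambda^2(\ell^\perp/\ell)\big).$$
The target is associated with $T_Y$ by a representation of $\mathrm{Sp}_6$. Lemma 5.1 gives $\deg G\le0$.

Suppose that $\deg G=0$. By the same lemma, the fibre of $\widetilde G$ at a general point $\ell\in D$ is invariant under the stabilizer of $\ell$ in $\mathrm{Sp}_6$. This stabilizer surjects onto $\mathrm{Sp}(\ell^\perp/\ell)$. Under that group, $\Lambda^2(\ell^\perp/\ell)$ is the sum of an irreducible 5-dimensional representation and the line spanned by a nondegenerate bivector. So $k=1$ or $5$.

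If $k=5$, replace $G$ by its orthogonal for the wedge pairing with values in $\det W$. This orthogonal is $(\Lambda^2W/G)^\vee\otimes\det W$, which has rank 1 and degree 0.

We may thus assume that $G$ is a line bundle of degree 0, generically spanned by a nondegenerate bivector. The Pfaffian $G^{\otimes2}\to\det W$ is nonzero. Its zero divisor has degree 0, so it is empty. Therefore $W\cong W^\vee\otimes G$, which forces $\kappa_3(W)=0$. This contradicts (4), because $\psi\ne0$. ∎

## 6. The sheaf $F$

### 6.1. A linearized bundle

Put $j=\iota\times\iota$. On $(Y^\circ\times Y^\circ)\setminus\Delta$, formula (6) gives $j^*W\cong W\otimes N'^{-1}\otimes N''$. Since $\iota^*N\cong N^{-1}$, the bundle
$$\mathcal E=\Lambda^2W\otimes N'^{-1}\otimes N''$$
satisfies $j^*\mathcal E\cong\mathcal E$. By Proposition 5.2, it is stable of degree 0, hence simple. After rescaling, this isomorphism is a $j$-linearization, unique up to sign.

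Consider a fixed point $(\operatorname{Ind}I_s,\operatorname{Ind}I_t)$ with $s\ne\pm t$. By adjunction, the fibre of $W$ there is
$$W_+\oplus W_-,\qquad W_\pm=\operatorname{Ext}^1_A(I_s,I_{\pm t}),$$
and both summands have dimension 2. The isomorphism $\operatorname{Ind}I_t\otimes\mathrm{sgn}\cong\operatorname{Ind}I_t$ is $\operatorname{diag}(1,-1)$ on $I_t\oplus I_{-t}$, and likewise for $s$. So, up to a common scalar, $j$ acts by $\pm1$ on $W_\pm$.

The fixed locus $(Z\times Z)\setminus\Delta$ is connected. **We choose the sign of the linearization** so that, up to a common line bundle twist, the $+1$ and $-1$ eigenbundles on it are
$$\mathcal E^+=W_+\otimes W_-,\qquad\mathcal E^-=\Lambda^2W_+\oplus\Lambda^2W_-.$$
Define
$$\theta=(\operatorname{ch}\mathcal E^+-\operatorname{ch}\mathcal E^-)\,e^{-c_1(\mathcal E)/6}.$$
In degrees at most 6, we regard $\theta$ as a class on $Z\times Z$, or on $T\times T$. This is legitimate because the omitted loci have codimension at least 4.

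**Lemma 6.1.** *There is a nondegenerate tensor $p\in H^1(T)\otimes H^1(T)$ such that*
$$\theta=2+\big(2\kappa_2(W)|_{Z\times Z}-2p^2\big)+(\text{terms of degree}\ge6).$$
*The tensor $p^2\in H^2(Z)\otimes H^2(Z)$ is nondegenerate.*

*Proof.* The universal sheaf $\mathcal I$ on $T\times A$ has Chern character $(1-[\Delta_A])e^{\wp}$, where $\wp$ is the Poincaré class. Use $\mathcal I$ to define $W_+$ as a bundle on the open set $s\ne\pm t$ of $T\times T$. Then $W_-=(1\times(-1))^*W_+$, and the pullback of $W$ is a line bundle twist of $W_+\oplus W_-$.

Let $p$ be the Künneth component of $c_1(W_+)$ in $H^1\otimes H^1$. The component of $\operatorname{ch}(\mathcal I)$ in $H^1(T)\otimes H^*(A)$ is
$$\wp-[\Delta_A]^{(1,3)}\in\big(H^1(\widehat A)\otimes H^1(A)\big)\oplus\big(H^1(A)\otimes H^3(A)\big).$$
This is a nondegenerate tensor in $H^1(T)\otimes H^{\mathrm{odd}}(A)$. By Grothendieck–Riemann–Roch, $p$ is obtained by contracting two copies of it with the Poincaré pairing on $H^{\mathrm{odd}}(A)$, up to signs on the two summands. Hence $p$ is nondegenerate. So is $p^2$, because $H^2(T)=\Lambda^2H^1(T)$.

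The class $\theta$ is unchanged by a common formal twist of $W_+$ and $W_-$. We may therefore assume that $c_1(W_\pm)=\pm p$. Then $\operatorname{ch}_2W_++\operatorname{ch}_2W_-=\kappa_2(W)$, and
$$\theta=\operatorname{ch}(W_+)\operatorname{ch}(W_-)-e^p-e^{-p}.$$
Expanding gives the formula. ∎

### 6.2. Definition of $F$

Let $Q\subset X^\circ\times X^\circ$ be the set of pairs with distinct images in $K$. Its complement in $X^\circ\times X^\circ$ has codimension 6. Hence the Künneth components of a class on $X\times X$ in bidegrees at most $(4,4)$ are determined by its restriction to $Q$.

Let $f\colon\widehat Q\to Q$ be the restriction of $\rho\times\rho$. It is finite and flat of degree 4. Pull $\mathcal E$ back to $\widehat Q$, keeping the same name. The linearization splits its direct image into invariant and anti-invariant parts,
$$f_*\mathcal E=F^+\oplus F^-,$$
each locally free of rank 12. **Let $F$ be the reflexive extension of $F^+$ to $X\times X$.**

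**Lemma 6.2.** *Let a bar denote averaging over $\langle\iota\rangle\times\langle\iota\rangle$. On $Q$,*
$$\kappa(F)=2\,\overline{\kappa(\mathcal E)}\,\cosh\frac{\delta'}2\cosh\frac{\delta''}2+2\,\theta\,\sinh\frac{\delta'}2\sinh\frac{\delta''}2.\tag{9}$$
*Here $\delta'\delta''\theta$ is a Gysin image from $R\times R$, as in §3.3.*

*Proof.* The relative Todd class of $\rho$ is
$$\operatorname{td}(\mathcal O(R))/\operatorname{td}(\mathcal O(2R))=\tfrac12(1+e^{-\delta}).$$
On cohomology, $f^*f_*$ is four times the average. Grothendieck–Riemann–Roch therefore gives
$$\operatorname{ch}F^++\operatorname{ch}F^-=\overline{\operatorname{ch}\mathcal E}\,(1+e^{-\delta'})(1+e^{-\delta''}).\tag{10}$$

Write $\rho_*\mathcal O=\mathcal O\oplus L$, so that $c_1(L)=-\delta$. Equivariantly, $\mathcal O(-R)=\rho^*L\otimes\chi$, where $\chi$ is the nontrivial character of the group of order 2. The Koszul resolution gives, in $j$-equivariant K-theory,
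$$[\mathcal E|_{R\times R}]=[\mathcal E](1-\chi L')(1-\chi L'').$$
Push forward by $f$ and subtract the anti-invariant part from the invariant part. If $i$ is the embedding of $(R\times R)\cap\widehat Q$ in $Q$, the result is
$$i_*([\mathcal E^+]-[\mathcal E^-])=([F^+]-[F^-])(1+L')(1+L'').$$
The image of $i$ is a transverse intersection of divisors of classes $2\delta'$ and $2\delta''$. So the left side has Chern character $(\operatorname{ch}\mathcal E^+-\operatorname{ch}\mathcal E^-)(1-e^{-2\delta'})(1-e^{-2\delta''})$. Hence
$$\operatorname{ch}F^+-\operatorname{ch}F^-=(\operatorname{ch}\mathcal E^+-\operatorname{ch}\mathcal E^-)(1-e^{-\delta'})(1-e^{-\delta''}).\tag{11}$$

The class $c_1(\mathcal E)$ is $j$-invariant and has the form $x'+y''$. It is therefore invariant under each of the two involutions. Take half the sum of (10) and (11), and multiply by $\exp\big(\frac12(\delta'+\delta'')-\frac16c_1(\mathcal E)\big)$. This gives the right side of (9). That expression has no term in $H^2$, so it equals $\kappa(F)$. ∎

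### 6.3. Proof of Theorem D

Since $W$ has rank 4, the splitting principle gives
$$\kappa_2(\mathcal E)=2\kappa_2(W),\qquad\kappa_3(\mathcal E)=0,\qquad\kappa_4(\mathcal E)=\tfrac12\kappa_2(W)^2-4\kappa_4(W).\tag{12}$$

**Property 2.** We have $\overline{\gamma_Y}=\gamma_V$. Equations (4), (9) and (12), with Lemma 6.1, give
$$\kappa_2(F)=\big(4a+\tfrac32\delta^2\big)'+\big(4a+\tfrac32\delta^2\big)''-4\gamma_V+\delta'\delta''.$$
By (3) and (5), $4a+\frac32\delta^2=-\frac12c_2(X)$. By (2), $-4\gamma_V+\delta'\delta''=-2\gamma_X$. This proves property 2.

**Property 3.** The averages of $\gamma_Y^2$ and $(\psi\otimes\psi)\gamma_Y$ are $\gamma_V^2+\gamma_B^2$ and $(\psi\otimes\psi)\gamma_V$. Also, $B$ restricts to zero on the fixed locus $Z$. The same equations therefore give
$$\begin{aligned}\kappa_4(F)^{(4,4)}={}&\gamma_B^2-8(\psi\otimes\psi)\gamma_V-\delta'\delta''p^2\\&+\gamma_V^2-\delta'\delta''\gamma_V+\tfrac12\big(a'\delta''^2+\delta'^2a''\big)+\tfrac3{16}\delta'^2\delta''^2.\end{aligned}$$
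The second line lies in $P\otimes P$, since $a\in P$ by (3) and (5).

The three terms of the first line are nondegenerate tensors on the summands $\operatorname{Sym}^2B$, $\psi(V)$ and $\delta H^2(Z)$ of (7), respectively. Thus the first line, viewed as a map $H^8(X)=H^4(X)^*\to H^4(X)$, has as image the sum of these three summands. The remaining summand $\operatorname{Sym}^2V$ lies in $P$. This proves property 3.

**Property 1.** For a torsion-free sheaf $G$ on $X\times X$ with $c_1(G)=x'+y''$, put
$$\mu_\eta(G)=q_X(x+y,\eta)/\operatorname{rk}G.$$
This is linear in $\eta$. For Kähler $\eta$, it is the slope with respect to $\eta'+\eta''$, up to a positive factor independent of $G$.

Remove the ramification divisors from $\widehat Q$. What remains is an open subset of $Y\times Y$ whose complement has codimension 2. On it, $f$ is étale and
$$f^*F=\mathcal E\oplus\mathcal E^\iota,\qquad\mathcal E^\iota:=(\iota\times1)^*\mathcal E.$$
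Both summands are stable of degree 0, and $\iota\times1$ exchanges them. They are not isomorphic. Indeed, an isomorphism would extend to their reflexive extensions to $Y\times Y$, whereas the components of $\kappa_2$ in $B\otimes B$ are $-2\gamma_B$ and $2\gamma_B$. These differ because $\dim B=23-7>0$.

Since $\delta\perp h$ and $q_Y=2q_X$ on $V$, we have $\deg f^*G=2\operatorname{rk}(G)\mu_h(G)$. In particular, $\mu_h(F)=0$.

Let $G\subset F$ have rank strictly between 0 and 12. Then $\deg f^*G\le0$. Suppose that equality holds. The kernel and image of each projection from $f^*G$ to a summand then have degree 0, so they have rank 0 or 6. Hence $G$ has rank 6. Both projections are nonzero, since $f^*G$ is invariant under $\iota\times1$. They are therefore injective. They are also isomorphisms in codimension 1, because nonzero effective divisors have positive degree. This gives $\mathcal E\cong\mathcal E^\iota$, a contradiction.

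So $\mu_h(G)<0$. Since $h$ is integral, in fact $\mu_h(G)\le-1/12$.

Choose Kähler classes $\alpha_1,\dots,\alpha_6$ forming a basis of $H^{1,1}(X,\mathbb R)$. The slopes of subsheaves of $F$ are bounded above for each Kähler class. So there is $C>0$ with $\mu_{\alpha_i}(G)-\mu_{\alpha_i}(F)\le C$ for all $i$ and $G$. For $\eta=h+\sum\varepsilon_i\alpha_i$ with all $\varepsilon_i>0$, we obtain
$$\mu_\eta(G)-\mu_\eta(F)\le-\tfrac1{12}+C\sum\varepsilon_i.$$
This is negative when the $\varepsilon_i$ are small. Since $h$ is nef on $X$, these classes $\eta$ form a nonempty open subset of the Kähler cone. This completes the proof of Theorem D, and hence of Theorem A. ∎

## 7. Proof of Corollary C

O'Grady's sixfold has an involution that acts trivially on $H^2$ and has a K3 surface among its fixed components [MW]. Automorphisms acting trivially on $H^2$ deform with the manifold [HT, Theorem 2.1], and their fixed loci deform smoothly. So there are embedded K3 surfaces $i_k\colon S_k\hookrightarrow X_k$, for $k=1,2$, that are deformations of one another.

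The class $[S_k]$ remains of Hodge type under all deformations of $X_k$. By the generalized Fujiki relation, there is a rational $c>0$, independent of $k$, such that
$$\int_{S_k}i_k^*x\cdot i_k^*y=c\,q_{X_k}(x,y).$$
Thus $i_k^*$ embeds $H^2(X_k)$ as a nondegenerate Hodge substructure of $H^2(S_k)$ whose complexification contains $H^{2,0}(S_k)$. Moreover,
$$\gamma_{X_k}\circ i_{k*}\circ i_k^*=c\cdot\mathrm{id}\quad\text{on }H^2(X_k).$$

Let $\varphi\colon H^2(X_1)\to H^2(X_2)$ be a Hodge isometry. By Witt's theorem, there is an isometry $g\colon H^2(S_1)\to H^2(S_2)$ with $g\,i_1^*=i_2^*\varphi$. It preserves $H^{2,0}$, so it is a Hodge isometry. By Buskin's theorem [Bu], it is algebraic. The class $\gamma_{X_2}$ is algebraic by property 2 of Theorem D and Theorem 2.1. Therefore
$$\varphi=c^{-1}\gamma_{X_2}\circ i_{2*}\circ g\circ i_1^*$$
is algebraic. ∎

## References

[BKR] T. Bridgeland, A. King, M. Reid, *The McKay correspondence as an equivalence of derived categories*, J. Amer. Math. Soc. 14 (2001).

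[BM] A. Bayer, E. Macrì, *Projectivity and birational geometry of Bridgeland moduli spaces*, J. Amer. Math. Soc. 27 (2014).

[Br] T. Bridgeland, *Stability conditions on K3 surfaces*, Duke Math. J. 141 (2008).

[Bu] N. Buskin, *Every rational Hodge isometry between two K3 surfaces is algebraic*, J. reine angew. Math. 755 (2019).

[Ch] F. Charles, *Remarks on the Lefschetz standard conjecture and hyperkähler varieties*, Comment. Math. Helv. 88 (2013).

[CM] F. Charles, E. Markman, *The standard conjectures for holomorphic symplectic varieties deformation equivalent to Hilbert schemes of K3 surfaces*, Compos. Math. 149 (2013).

[DWZ] Donovan, Wang, Zhang, *D-equivalence conjecture for hyperkähler varieties of generalized Kummer type*, arXiv:2611.04118.

[FF] S. Floccari, L. Fu, *The Hodge conjecture for Weil fourfolds with discriminant 1 via singular OG6-varieties*; and *The hyper-Kummer construction*, arXiv:2607.07528.

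[Fl] S. Floccari, *On the motive of O'Grady's six-dimensional hyper-Kähler varieties*, Épijournal Géom. Algébrique 7 (2023).

[Fo] J. Foster, *The Lefschetz standard conjectures for IHSMs of generalized Kummer deformation type in certain degrees*, Eur. J. Math. 10 (2024).

[HS] M. Hartlieb, S. Shah, *Equivalences via twisted hyperholomorphic sheaves from transverse Lagrangian fibrations*, arXiv:2608.13403.

[HT] B. Hassett, Y. Tschinkel, *Hodge theory and Lagrangian planes on generalized Kummer fourfolds*, Mosc. Math. J. 13 (2013).

[Ka] D. Kaledin, *Symplectic singularities from the Poisson point of view*, J. reine angew. Math. 600 (2006).

[Kl] S. Kleiman, *Algebraic cycles and the Weil conjectures*, in Dix exposés sur la cohomologie des schémas, 1968.

[Kum] *On the Hodge conjecture for hyper-Kähler varieties of generalized Kummer type: the remaining cases*, arXiv:2612.01140.

[KV] D. Kaledin, M. Verbitsky, *Hyperkähler manifolds*, International Press, 1999.

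[LS] M. Lehn, C. Sorger, *La singularité de O'Grady*, J. Algebraic Geom. 15 (2006).

[M1] E. Markman, *Generators of the cohomology ring of moduli spaces of sheaves on symplectic surfaces*, J. reine angew. Math. 544 (2002).

[M2] E. Markman, *The Beauville–Bogomolov class as a characteristic class*, J. Algebraic Geom. 29 (2020).

[M3] E. Markman, *Stability of a natural sheaf over the cartesian square of the Hilbert scheme of points on a K3 surface*, preprint, 2015.

[M4] E. Markman, *Rational Hodge isometries of hyper-Kähler varieties of $K3^{[n]}$ type are algebraic*, Compos. Math. 160 (2024).

[MMS] E. Macrì, S. Mehrotra, P. Stellari, *Inducing stability conditions*, J. Algebraic Geom. 18 (2009).

[MRS] G. Mongardi, A. Rapagnetta, G. Saccà, *The Hodge diamond of O'Grady's six-dimensional example*, Compos. Math. 154 (2018).

[MW] G. Mongardi, M. Wandel, *Automorphisms of O'Grady's manifolds acting trivially on cohomology*, Algebr. Geom. 4 (2017).

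[MYY] H. Minamide, S. Yanagida, K. Yoshioka, *The wall-crossing behavior for Bridgeland's stability conditions on abelian and K3 surfaces*, J. reine angew. Math. 735 (2018).

[MZ] A. Marian, X. Zhao, *On the group of zero-cycles of holomorphic symplectic varieties*, Épijournal Géom. Algébrique 4 (2020).

[OG] K. O'Grady, *A new six-dimensional irreducible symplectic variety*, J. Algebraic Geom. 12 (2003).

[PR] A. Perego, A. Rapagnetta, *Deformation of the O'Grady moduli spaces*, J. reine angew. Math. 678 (2013).

[Ra] A. Rapagnetta, *Topological invariants of O'Grady's six dimensional irreducible symplectic variety*, Math. Z. 256 (2007).
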